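\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\C{\mathbb C}
\def\BZ{\mathbb Z}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\cN{\mathcal N}
\def\cH{\mathcal H}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\sS{\mathsf S}
\def\bD{\mathbf D}
\def\ot{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}
\title[$SL(n)$-skein modules at roots of unity]{On $SL(n)$-skein modules of closed three manifolds at roots of unity}
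\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Skein theory, $SL(n)$, Frobenius homomorphism, Character scheme, Nilpotent cone}

\begin{abstract}
We study the $SL(n)$-skein module $S_n(M,v)$ of a closed three manifold as a module over its classical limit, when $v$ is a root of unity whose order is larger than $n$ and coprime with $2n$.

We determine this module near every point of the character scheme, including all reducible and non-reduced points. It is the degree zero cohomology of a classical complex, built from the derived representation scheme and the nilpotent cone of $\mathfrak{sl}_n$. In particular its local structure is independent of the root of unity. We show that it is free of rank one near every multiplicity free character and every rigid character.

When the character scheme is finite, we prove that the dimension of $S_n(M,v)$ equals the rank of the skein module completed at $v=1$. It is therefore a lower bound for the generic dimension.
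\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$ and fix $n\geq 2$. We write $G=SL(n,\C)$, $\fg=\mathfrak{sl}_n$, and $\cN\subset\fg$ for the cone of nilpotent matrices. The coordinate ring of an affine scheme $Y$ is $\cO(Y)$. A root of unity $v$ is called {\bf good} if its order $m$ satisfies $m>n$ and $\gcd(m,2n)=1$.

Throughout, $M$ is a closed connected oriented three manifold and $S_n(M,v)$ is its $SL(n)$-skein module \cite{Si,LS}. The {\bf character scheme} is
$$X_n(M)=\Spec\cO(\Hom(\pi_1(M),G))^G,$$
and we keep its nilpotents. A spin structure identifies $S_n(M,1)$ with $\cO(X_n(M))$.

For three manifolds with markings, Wang described the classical limit of the stated $SL(n)$-skein module and made it act on the skein module at a root of unity through the Frobenius homomorphism \cite{W}; see also \cite{KLW}. He conjectured that such an action exists without markings, and proposed to study the fibers of the resulting sheaf. For closed $M$ and good $v$, the module $S_n(M,v)$ is finitely generated over $\cO(X_n(M))$ (Proposition \ref{derived}). The purpose of this paper is to say which module it is.

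For $n=2$, Farajzadeh-Tehrani, Frohman and Kania-Bartoszynska proved that it is free of rank one near an irreducible character \cite{FFK}. Reducible characters were studied under reducedness assumptions by Detcherry, Kalfagianni and Sikora \cite{DKS} and by Korinman \cite{Ko}. In higher rank, Ganev, Jordan and Safronov proved Azumaya properties for quantum character varieties of surfaces \cite{GaJS}, and Kinnear proved an invertibility theorem over the character stack \cite{Ki}. As Brown and Ha\"ioun explain \cite{BH}, these higher rank results concern the admissible skein theory, in which a projective color must be present, and the comparison maps with ordinary skein theory can have both kernel and cokernel. The difficulty is that taking quantum group invariants is not exact at a root of unity. We will compute the effect of this exactly.

Choose a Heegaard splitting of genus $g\geq2$. The representation varieties $Y_1,Y_2$ of the two handlebodies lie in $G^{2g}$. Let $K$ be the complex of functions on their derived intersection, so that $H^0(K)=\cO(\Hom(\pi_1(M),G))$. Both $Y_i$ satisfy the surface group relation. This gives anticommuting operators $\theta_a$ of degree $-1$ on $K$, indexed by a basis of $\fg$. Let $\xi_a$ be the dual coordinates on $\fg$, placed in degree $2$, and set
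$$\cH_n(M)=H^0\Big(\big(K\ot\cO(\cN)\big)^G,\ d+\sum_a\theta_a\xi_a\Big).$$
The precise construction is Definition \ref{dfH}. It involves no quantum parameter.

\begin{theorem}\label{main}
Let $v$ be a good root of unity. For every closed point $x\in X_n(M)$, the localizations $S_n(M,v)_x$ and $\cH_n(M)_x$ are isomorphic modules over the local ring of $X_n(M)$ at $x$.
\end{theorem}

There is no assumption on $M$ or on $x$. The {\bf reduced skein module} at $x$ is $S_n(M,v)/\fm_xS_n(M,v)$, where $\fm_x$ is the maximal ideal of $x$.

\begin{corollary}\label{indep}
For any two good roots of unity $v,v'$, possibly of different orders, $S_n(M,v)$ and $S_n(M,v')$ are locally isomorphic over $X_n(M)$. In particular their reduced skein modules have the same dimension at every character.
\end{corollary}

Let $\rho$ be a semisimple representation with character $x$. We call $x$ {\bf multiplicity free} if the irreducible summands of $\rho$ are pairwise non-isomorphic. We call $x$ {\bf rigid} if $H^1(M;\fg_{\mathrm{Ad}\rho})=0$.

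\begin{theorem}\label{free}
Let $v$ be a good root of unity. If $x$ is multiplicity free or rigid, then $S_n(M,v)_x$ is free of rank one over the local ring of $X_n(M)$ at $x$.
\end{theorem}

Corollary \ref{indep} lets us pass from roots of unity to a formal parameter. Let $S_n(M)$ be the skein module over $\C[v^{\pm1}]$, and let $\widehat S_n(M)$ be its $(v-1)$-adic completion. This completion is studied by means of perverse sheaves in \cite{PS}.

\begin{theorem}\label{finite}
Suppose $X_n(M)$ is finite. For every good root of unity $\zeta$ we have
$$\dim_\C S_n(M,\zeta)=\operatorname{rank}_{\C[[v-1]]}\widehat S_n(M)\leq\dim_{\C(v)}S_n(M)\ot\C(v).$$
\end{theorem}

For $n=2$, comparisons of this kind were obtained in \cite{DKS} under a tameness assumption; see also \cite{LB}. Theorem \ref{finite} needs neither tameness nor reducedness.

\begin{corollary}\label{cor}
(a) If $S_n(M)$ is finitely generated over $\C[v^{\pm1}]$, then it has no $(v-\zeta)$-torsion for any good root of unity $\zeta$.

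(b) If $X_n(M)$ is finite and each of its points is multiplicity free or rigid, then $\dim S_n(M,\zeta)=\dim\cO(X_n(M))$ for every good $\zeta$, and $\widehat S_n(M)$ is free. In particular, if $\pi_1(M)$ is finite, this dimension is the number of conjugacy classes of representations $\pi_1(M)\to G$.
\end{corollary}

The use of a Heegaard splitting together with an Azumaya algebra follows \cite{FFK,Ko}. The $\theta_a$ are the operators of Gulliksen \cite{Gu}. The twist by $\cO(\cN)$ is modelled on the nilpotent singular support of Arinkin and Gaitsgory \cite{AG}, and it enters through the theorem of Ginzburg and Kumar \cite{GK}. Our main step is to add to the Heegaard surface a hole colored by the Steinberg module. After this the skein theory becomes classical, and the contribution of the hole can be divided out.

\section{Preliminary}

In this section we collect the known results that we use. Until Section \ref{secfinite}, $v$ is a fixed good root of unity of order $m$. We set $q=v^{2n}$ and $N=n^2-1$, and identify $\fg$ with its dual by the trace form.

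\subsection{The quantum group}

Let $U$ be Lusztig's quantum group for $\fg$ at $q$, and $u\subset U$ the small quantum group. Let $\cC$ be the braided category of $O_q(SLn)$-comodules, which we view as $U$-modules. Lusztig's Frobenius map identifies $\Rep G$ with the objects of $\cC$ on which $u$ acts trivially. The braiding with such an object is the flip. Every algebra homomorphism from $u$ to a commutative algebra is the counit.

The category $\cC$ is generated by its finite dimensional projective objects. These are tilting modules, and they remain projective over $u$. The Steinberg module $\mathrm{St}$ is simple and projective, both in $\cC$ and over $u$, and its dimension is a power of $m$. Every finite dimensional object is quasi-isomorphic to a bounded complex of tilting modules.

An object $X$ is {\bf good} if $\Ext^{>0}_{\cC}(T,X)=0$ for all tilting modules $T$. This is equivalent to having a good filtration, and tensor products of good objects are good. For these facts see \cite{An,AST}.

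A complex is {\bf $T$-exact} if $\Hom_\cC(T,-)$ makes it exact for all tilting $T$. Such a complex is exact. By the long exact sequence of $\Ext$, a resolution of a good object by good objects is $T$-exact if and only if all its syzygies are good.

\begin{theorem}(\cite{GK})\label{GK}
There is a $G$-equivariant isomorphism of graded algebras $H^*(u,\C)\simeq\cO(\cN)$, where linear functions have degree $2$.
\end{theorem}

By Kostant's theorem, the ideal of $\cN$ is generated by the basic invariant polynomials $p_2,\dots,p_n$, of degrees $2,\dots,n$, and they form a regular sequence.

We use $O$ to denote the reflection equation algebra, the transmutation of $O_q(SLn)$. It is a good algebra object of $\cC$. It contains $R=\cO(G)$ as a central subalgebra, over which it is projective of rank $m^N$ \cite{DL}. Let $\fm_1\subset R$ be the ideal of the identity. Since $u$ is factorizable, the Drinfeld map identifies $O/\fm_1O$ with $u$ (see \cite[Section 3]{GaJS}). In this way every object of $\cC$ is an $O$-module in $\cC$.

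\subsection{Stated skein modules and the Frobenius homomorphism}

Because $m>n$, the quantum integers $[1],\dots,[n]$ are invertible. The additive Karoubi envelope of the category of $n$-webs is then the category of tilting modules \cite{Po,CKM,El}. So we may compute skein modules using ribbon graphs colored by tilting modules. We fix a spin structure on $M$, which takes care of the sign in the ribbon structure.

Let $(Y,e)$ be a connected three manifold with one marking. Its stated skein module $S_n(Y,e,v)$ is an object of $\cC$. If $Y$ is a handlebody of genus $k$, this object is $O^{\ot k}$ \cite[Section 7]{LS}.

\begin{theorem}(\cite[Sections 5, 7, 8]{W})\label{Frob}
We have $S_n(Y,e,1)\simeq\cO(\Hom(\pi_1(Y),G))$. This algebra acts on $S_n(Y,e,v)$, a stated arc acting by insertion of its $m$ parallel copies. The inserted skeins are transparent, and the construction commutes with embeddings and with the splitting map.
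\end{theorem}

Since the coaction is a splitting map, this action is a morphism in $\cC$.

\subsection{Heegaard splittings}\label{Heeg}

Fix a Heegaard splitting of genus $g\geq2$, and remove a small ball centered on the Heegaard surface. This does not change the skein module. What remains is $H_1\cup_\Sigma H_2$, where $\Sigma$ has genus $g$ and one boundary circle. We put one marking on that circle. Let $D$ be the stated skein algebra of $\Sigma$, and $L_i$ the stated skein module of $H_i$. Then $L_1$ is a right $D$-module and $L_2$ is a left $D$-module in $\cC$.

Put $Z=\cO(G^{2g})$ and $Y_i=\Hom(\pi_1(H_i),G)\subset G^{2g}$. Let $\mu:G^{2g}\to G$ be the holonomy around $\partial\Sigma$. Then $Y_i\simeq G^g$ and $\mu(Y_i)=\{1\}$. By Theorem \ref{Frob}, $Z$ is central in $D$ and acts on $L_i$ through $\cO(Y_i)$. The module $D$ is projective over $Z$ of rank $m^{2gN}$, and $L_i$ is projective over $\cO(Y_i)$ of rank $m^{gN}$. A subscript $\rho$ will denote the fiber at $\rho\in G^{2g}$.

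The algebra $D$ is the moduli algebra of $\Sigma$ \cite{LS,BBJ1,BFR}. It is the braided tensor product of $g$ copies of the genus one algebra $D_1$. The algebra $D_1$ has the form $O\ot O$ and is free over the factor belonging to the meridian, and the module of the solid torus is $D_1\ot_O\C$ \cite{GuJS}. With handles adapted to $H_2$, the module $L_2$ is the tensor product of $g$ copies of the latter.

\begin{theorem}(\cite[Theorem 1.1]{GaJS})\label{Azu}
If $\mu(\rho)$ lies in the open Bruhat cell, in particular if $\mu(\rho)=1$, then $D_\rho$ is a matrix algebra, of size $m^{gN}$.
\end{theorem}

It makes no difference whether this is stated for $SL(n)$ or for $PGL(n)$. Indeed, since $\gcd(m,n)=1$, the algebra for $SL(n)$ is the pullback of the algebra for $PGL(n)$ along $SL(n)^{2g}\to PGL(n)^{2g}$.

We also need the surface obtained by making one more hole in $\Sigma$. Its algebra is the braided tensor product $D\ot O$. A collar of the marked boundary circle gives a quantum moment map $\mu':O\to D\ot O$ \cite{BBJ2,Sa}. By Theorem \ref{Frob}, its restriction to $R$ is pullback along the product of $\mu$ and the holonomy of the new hole. Define
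$$\bD=(D\ot O)/(\mu'(\fm_1))=D\ot_RO.$$
Here $R$ acts on $D$ through $\mu$, and on $O$ through the inverse of the holonomy of the hole. The map $\mu'$ induces $\iota:u\to\bD$, and the moment map equation says that the action of $u$ on $\bD$ is inner:
\begin{equation}\label{inner}
h\triangleright a=\iota(h_{(1)})\,a\,\iota(Sh_{(2)}),\qquad h\in u,\ a\in\bD.
\end{equation}

\subsection{Conventions for complexes}\label{dg}

Complexes are graded cohomologically. Let $\Lambda$ be the exterior algebra on $\fg$, with generators $\theta_a$ of degree $-1$. Let $\sS=\cO(\fg)$, with the dual generators $\xi_a$ of degree $2$. For a bounded dg $\Lambda$-module $E$ and a dg $\sS$-module $J$, we write
$$E\boxtimes J=\Big(E\ot J,\ d_E+d_J+\sum_a\theta_a\xi_a\Big).$$
Filtering $E$ shows that $\boxtimes$ preserves quasi-isomorphisms in each variable. We use the following standard facts of Koszul duality.

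(1) $E\boxtimes\sS$ computes $\RHom_\Lambda(\C,E)$. If $E$ is finite dimensional, then $F\boxtimes(E^*\boxtimes\sS)$ computes $\RHom_\Lambda(E,F)$.

(2) $\Lambda\boxtimes J$ computes $\C\ot^L_\sS J$ up to a shift, and $\Lambda\boxtimes(E\boxtimes\sS)\simeq E[N]$.

A dg $\Lambda$-module in nonpositive degrees with bounded cohomology will be replaced, when necessary, by a quasi-isomorphic truncation $\tau_{\geq-k}$.

Let $s_a\in R$ be the coordinates of the map $y\mapsto y-\frac1n\mathrm{tr}(y)I$ from $G$ to $\fg$. They form a regular sequence, whose zero scheme is the center of $G$. For an $R$-algebra $B$, we write $B[\theta]$ for the dg algebra $B\ot\Lambda$ with $d\theta_a=s_a$. A $B$-module killed by $\fm_1$ is a $B[\theta]$-module on which the $\theta_a$ act by zero.

\begin{definition}\label{dfH}
Choose a Tate resolution $P^{cl}\to\cO(Y_2)$, that is, a resolution by a $G$-equivariant commutative dg algebra, free over $Z[\theta]$ with finitely many generators in each degree. For a fixed $k\geq 2gN$, put
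$$K=\cO(Y_1)\ot_Z\tau_{\geq-k}P^{cl},\qquad \cH_n(M)=H^0\big((K\boxtimes\cO(\cN))^G\big).$$
\end{definition}

Thus $K$ is a commutative dg $\Lambda$-algebra with $H^{-i}(K)=\Tor_i^Z(\cO(Y_1),\cO(Y_2))$. The $Z^G$-module $\cH_n(M)$ has a finite filtration whose graded pieces are subquotients of $(H^{-2j}(K)\ot\cO(\cN)_j)^G$, where $j$ is the polynomial degree. So it is finitely generated and supported on $X_n(M)$.

\section{The skein module as derived invariants}

In this section we express $S_n(M,v)$ through the cohomology of $U$. The point requiring care is that the resolution given by skein theory has finite length.

For a three manifold $Y$ with one marking, let $\Sk(Y;T)$ be the skein module of ribbon graphs with one end, colored by $T$, at the marking.

\begin{lemma}\label{handle}
If $Y$ is a handlebody, stating the end gives an isomorphism $\Sk(Y;T)\simeq\Hom_\cC(T,S_n(Y,e,v))$ for every tilting module $T$.
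\end{lemma}
\begin{proof}
Cutting along $k$ meridian disks writes $\Sk(Y;T)$ as the coend of
$$\Hom_\cC(T,\,T_1^*\ot T_1\ot\dots\ot T_k^*\ot T_k)$$
over tilting modules $T_1,\dots,T_k$. So it suffices to show that, for good $X$ and $X'$, the coend of $(X\ot T_1^*\ot T_1\ot X')^U$ over $T_1$ is $(X\ot O\ot X')^U$.

Consider the bar complex of $U\ot U$-modules
$$\dots\to\bigoplus_{T_0,T_1}T_1^*\ot\Hom_\cC(T_0,T_1)\ot T_0\to\bigoplus_{T_0}T_0^*\ot T_0\to O_q(SLn)\to0 .$$
For tilting $T'$ and $T''$, Frobenius reciprocity gives
$$\Ext^i_{U\ot U}(T'^*\ot T'',O_q(SLn))=\Ext^i_\cC(T'',T').$$
Hence $O_q(SLn)$ is good for $U\ot U$. Moreover $\Hom_{U\ot U}(T'^*\ot T'',-)$ turns the complex into the bar resolution of $\Hom_\cC(T'',T')$, which is exact. So the complex is $T$-exact for $U\ot U$, and its syzygies are good. They remain good for the diagonal action of $U$, and after tensoring with $X$ and $X'$. Taking $U$-invariants therefore preserves exactness, which is the claim.
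\end{proof}

We call a module over an algebra $B$ in $\cC$ {\bf perfect} if it is a direct summand of a module with a finite resolution by modules $B\ot V_i$, where each $V_i$ is a direct sum of copies of one finite dimensional object.

\begin{lemma}\label{perfect}
Every finite dimensional $O$-module $W$ in $\cC$ is perfect. The $D$-module $L_2$ is perfect.
\end{lemma}
\begin{proof}
The quantum matrix algebra $O_q(M(n))$ is quadratic, and its ordered monomials form a basis \cite{PW}. It therefore has a Koszul bimodule resolution of length $n^2$, with finite dimensional generating spaces $E_i$, which is equivariant for the left and right coactions. Transmutation is an exact monoidal functor from bicomodules to $\cC$ \cite{Ma}. It carries $O_q(M(n))$ to a graded algebra $B$ with a central invariant element $\det$ such that $B/(\det-1)=O$. Tensoring the transmuted resolution with $W$ gives a finite resolution of the $B$-module $W$ by $B\ot E_i\ot W$.

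Let $z$ be a central invariant variable. The map $B\to O[z^{\pm1}]$, $b\mapsto bz^{\deg b}$, identifies $O[z^{\pm1}]$ with $B[\det^{-1}][z]/(z^n-\det)$, so it is flat. Base change gives a finite resolution of $W\ot\C[z]/(z^n-1)$ by $O[z^{\pm1}]\ot E_i\ot W$. The summand where $z=1$ is $W$, so $W$ is perfect.

The second statement follows from the case $W=\C$ and the description of $L_2$ in Subsection \ref{Heeg}.
\end{proof}

\begin{proposition}\label{derived}
Put $K_v=L_1\ot^L_DL_2$. This complex has bounded cohomology, and
$$S_n(M,v)\simeq H^0(U,K_v)$$
as $Z^G$-modules, where the right side is hypercohomology. The action factors through $\cO(X_n(M))$, and $S_n(M,v)$ is finitely generated.
\end{proposition}

Here $Z^G\subset D^U$ acts on $S_n(M,v)$ by inserting transparent skeins near $\Sigma$.

\begin{proof}
Set $W_0=L_2$. Inductively, let $T_i=\bigoplus_T\Hom_\cC(T,W_i)\ot T$, the sum being over indecomposable tilting modules, and let $W_{i+1}$ be the kernel of $D\ot T_i\to W_i$. This is a $T$-exact resolution of $L_2$, so every $W_i$ is good.

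The skein module of $H_1\cup_\Sigma H_2$ is the tensor product of $\Sk(H_1;-)$ and $\Sk(H_2;-)$ over the skein category of $\Sigma$ \cite[Section 2]{GuJS}. By Lemma \ref{handle}, this category consists of the $D$-modules $D\ot T$, and the two functors are $(L_1\ot_D-)^U$ and $\Hom_D(-,L_2)^U$. By $T$-exactness, $D\ot T_1\to D\ot T_0$ gives a presentation of the second functor by sums of representable functors. Thus
\begin{equation}\label{coker}
S_n(M,v)=\operatorname{coker}\big((L_1\ot T_1)^U\to(L_1\ot T_0)^U\big).
\end{equation}

Next take $\Ext$ groups in the category of $D$-modules in $\cC$. We have $\Ext^j_D(D\ot V,X)=\Ext^j_\cC(V,X)$. For finite dimensional $V$ and good $X$, this vanishes for $j$ above a bound depending only on $V$. By Lemma \ref{perfect} and dimension shifting,
$$\Ext^1_D(W_{k-1},W_k)=\Ext^k_D(L_2,W_k)=0$$
for large $k$. So $W_{k-1}$ is a summand of $D\ot T_{k-1}$, and we may end the resolution with it. Applying $L_1\ot_D-$, we represent $K_v$ by a finite complex of good objects. Its invariants compute $H^*(U,K_v)$, and \eqref{coker} gives the isomorphism.

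Every web can be pushed into either handlebody, so $S_n(M,v)$ is a quotient of $L_i^U$ for $i=1,2$. Hence it is killed by the invariant parts of the ideals of $Y_1$ and $Y_2$. Their sum is the kernel of $Z^G\to\cO(X_n(M))$. Finally $L_1^u$ is finitely generated over $\cO(Y_1)$, so $L_1^U=(L_1^u)^G$ is finitely generated over $\cO(Y_1)^G$.
\end{proof}

\section{Proof for Theorem \ref{main}}\label{secmain}

Fix a closed point $x\in X_n(M)$ and a semisimple representation $\rho$ with character $x$. Let $H\subset G$ be its stabilizer. A hat denotes base change from $Z^G$ to its completion at $x$. Let $I\subset\widehat Z$ be the ideal of the closed orbit $G/H$ of $\rho$.

Every proper $G$-stable ideal of $\widehat Z$ is contained in $I$, and the annihilator of a finitely generated $\widehat Z$-module in $\cC$ is $G$-stable. So such a module vanishes if it vanishes modulo $I$. We refer to this as Nakayama's lemma.

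\subsection{Adding a Steinberg hole}

Put $N_1=L_1\ot\mathrm{St}^*$ and $N_2=L_2\ot\mathrm{St}$. These are a right and a left $\bD$-module in $\cC$. The module $N_i$ is projective over $\cO(Y_i)$ of rank $r=m^{gN}\dim\mathrm{St}$, which is a power of $m$.

\begin{lemma}\label{fiber}
For $y\in Y_i$, the fiber $N_{i,y}$ is the simple module of a matrix block of $\bD_y$, the same block for $i=1,2$ if $y\in Y_1\cap Y_2$. The action of $u$ on $N_2$ is multiplication by $\iota$.
\end{lemma}
\begin{proof}
By Theorem \ref{Azu} and a count of dimensions, $L_{i,y}$ is the simple module of the matrix algebra $D_y$. The algebra $\bD_y$ is the braided tensor product $D_y\ot u$. The central idempotent of $u$ belonging to $\mathrm{St}$ is invariant, so it is central in $\bD_y$. It cuts out $D_y\ot\End(\mathrm{St})$. This is a matrix algebra of size $r$, because in a rigid braided category the braided tensor product of $\End(X)$ and $\End(X')$ is $\End(X\ot X')$. This proves the first statement.

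By \eqref{inner}, the formula $\varphi(h)(w)=\iota(Sh_{(1)})(h_{(2)}\triangleright w)$ defines an algebra homomorphism $\varphi:u\to\End_\bD(N_2)$. The target is commutative, since $Y_2$ is reduced and all fibers of $N_2$ are simple. So $\varphi$ is the counit, and $h\triangleright w=\iota(h_{(1)})\varphi(h_{(2)})w=\iota(h)w$.
\end{proof}

\begin{lemma}\label{split}
There is a $\widehat\bD$-module $Q$ in $\cC$, finitely generated and projective over $\widehat\bD$, with isomorphisms in $\cC$
$$\widehat{\cO(Y_2)}\ot_{\widehat Z}Q\simeq\widehat N_2,\qquad \widehat N_1\ot_{\widehat\bD}Q\simeq\widehat{\cO(Y_1)}.$$
The first is $\widehat\bD$-linear and the second is $\widehat Z$-linear.
\end{lemma}
\begin{proof}
Choose a finite dimensional projective $V\in\cC$ with a surjection $\bD\ot V\to N_2$. By Lemma \ref{fiber}, its completion factors through $Q'=\widehat\bD\ot_uV$. This is an object of $\cC$. It is projective over $\widehat\bD$, and $u$ acts on it through $\iota$.

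If $u$ acts through $\iota$ on two finitely generated $\widehat\bD$-modules in $\cC$, then it acts trivially on the space of $\widehat\bD$-linear maps between them. That space is then a rational $G$-module, so taking invariants is exact on such spaces.

The module $\widehat N_2/I$ is flat over $\cO(G/H)$ with projective fibers, so it is projective over $\widehat\bD/I$. By the previous paragraph, the surjection $Q'/I\to\widehat N_2/I$ splits equivariantly. The corresponding idempotent lies in a quotient of $\End_{\widehat\bD}(Q')^G$. This algebra is finite over a complete local ring, so the idempotent lifts. Let $Q$ be the image of a lift.

By Nakayama's lemma $Q\to\widehat N_2$ is surjective. The module $Q$ is projective over $\widehat Z$. Its rank is $r$ on the closed orbit, hence everywhere. Comparing ranks gives the first isomorphism.

Now $\mathcal L=\widehat N_1\ot_{\widehat\bD}Q$ is projective over $\widehat{\cO(Y_1)}$, and it has rank one by Lemma \ref{fiber}. So $u$ acts on it through a commutative algebra, hence trivially. Thus $\mathcal L$ is a $G$-equivariant invertible module. Let $\chi$ be the character of $H$ on $\mathcal L_\rho$. If $\chi=1$, then $\mathcal L/I$ has an invariant generator, which lifts to an invariant generator of $\mathcal L$. It remains to show that $\chi=1$.

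Write $\rho=\bigoplus_j\rho_j^{\oplus k_j}$ in block diagonal form, where the $\rho_j$ are distinct and irreducible of dimension $d_j$. Then
$$H=\Big\{(h_j)\in\prod_jGL(k_j)\ \Big|\ \prod_j\det(h_j)^{d_j}=1\Big\}.$$
A character of $H$ is determined by its values on diagonal matrices. The torsion subgroup of the character group has order $\gcd(d_j)$, which divides $n$.

The diagonal torus acts on all objects of $\cC$ through their weights, and $t$ acts on an object of $\Rep G$ as $t^m\in G$. The determinant of $N_i$ over $\cO(Y_i)\simeq\cO(G^g)$ has a generator which is unique up to a scalar, and is therefore a weight vector. Its weight is zero, because the fiber of $N_i$ at the trivial representation is an object of $\cC$, whose weights sum to zero. So if $t^m\in H$, then $t$ acts on both $N_{1,\rho}$ and $N_{2,\rho}$ with determinant one. The perfect pairing $N_{1,\rho}\ot N_{2,\rho}\to\mathcal L_\rho$ gives $\chi(t^m)^r=1$. Hence $\chi^r=1$. Since $\gcd(r,n)=1$, we get $\chi=1$.
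\end{proof}

\subsection{Removing the hole}

Choose semifree resolutions in $\cC$, in nonpositive degrees,
$$P\to L_2\ \text{ over }D[\theta],\qquad P'\to\mathrm{St}\ \text{ over }O[\theta],$$
where $P'$ has finitely many generators in each degree. We use the model $K_v=L_1\ot_DP$, and put $E'=\mathrm{St}^*\ot_OP'$. Both are semifree dg $\Lambda$-modules in $\cC$.

The dg algebra $R[\theta]$ is quasi-isomorphic to a finite product of copies of $\C$, and $O$ is flat over $R$. So $\C\ot_{R[\theta]}P'$ is a resolution of $\mathrm{St}$ by free $u$-modules. Hence
\begin{equation}\label{unit}
\C\ot_\Lambda E'\simeq\mathrm{St}^*\ot_u\mathrm{St}=\C .
\end{equation}
In particular, if we forget the action of $U$, then $E'$ is quasi-isomorphic to $\Lambda$. Let $E$ be a finite dimensional truncation of $E'$ that is quasi-isomorphic to it, and set
$$J=E^*\boxtimes\sS .$$
This is a dg $\sS$-module in $\cC$, bounded below. By \eqref{unit}, its cohomology is $\C$, in degree zero. It does not depend on $M$.

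\begin{proposition}\label{kunneth}
There is a $\widehat{Z}^G$-linear isomorphism $\widehat K_v\simeq\widehat K\boxtimes J$ in the derived category of $\cC$.
\end{proposition}
\begin{proof}
The dg $\bD[\theta]$-module $P\ot_{R[\theta]}P'$ is semifree. It resolves $N_2$, since it is quasi-isomorphic to $L_2\ot(\C\ot_{R[\theta]}P')$. Braiding the two middle factors gives an isomorphism of dg $\Lambda$-modules in $\cC$
$$N_1\ot_\bD(P\ot_{R[\theta]}P')\simeq K_v\ot_\Lambda E'.$$

By Lemma \ref{split}, $P^{cl}\ot_ZQ$ is a second dg $\widehat\bD[\theta]$-resolution of $\widehat N_2$ whose terms are projective over $\widehat\bD$, and
$$\widehat N_1\ot_{\widehat\bD}(P^{cl}\ot_ZQ)\simeq\widehat K.$$
Both resolutions receive quasi-isomorphisms from a third one, namely a semifree resolution in $\cC$ of their fiber product over $\widehat N_2$. The functor $\widehat N_1\ot_{\widehat\bD}-$ preserves these quasi-isomorphisms. Thus
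\begin{equation}\label{KE}
\widehat K_v\ot_\Lambda E\simeq\widehat K
\end{equation}
as dg $\Lambda$-modules in $\cC$.

Let $F$ be a bounded truncation of $\widehat K_v\ot_\Lambda E$, quasi-isomorphic to it. The coevaluation of $E$ gives a chain map in $\cC$
$$\widehat K_v\longrightarrow F\boxtimes(E^*\boxtimes\sS)=F\boxtimes J .$$
After forgetting $U$, this is the unit map $\widehat K_v\to\RHom_\Lambda(E,\widehat K_v\ot^L_\Lambda E)$. It is a quasi-isomorphism because $E\simeq\Lambda$. Now \eqref{KE} completes the proof.
\end{proof}

\subsection{The nilpotent cone}

Let $\mathcal I$ be an injective resolution of $\C$ in $\cC$. For a bounded below complex $X$ in $\cC$, the complex of $G$-modules $(X\ot\mathcal I)^u$ computes $H^*(u,X)$.

\begin{lemma}\label{nilcone}
The $G$-equivariant dg $\sS$-module $J'=(J\ot\mathcal I)^u$ is quasi-isomorphic to $\cO(\cN)$.
\end{lemma}
\begin{proof}
Since $J\simeq\C$ in the derived category of $\cC$, Theorem \ref{GK} gives $H^*(J')=\cO(\cN)$. Each $\xi_a$ acts on $J$ as a class in $H^2(u,\C)\simeq\fg$, and so acts on $H^*(J')$ by multiplication with that class. By equivariance, the resulting map $\fg\to\fg$ is a scalar $c$.

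We claim that $c\neq0$. By Lemma \ref{perfect}, $E\simeq\mathrm{St}^*\ot_O^L\mathrm{St}$ is a summand, in the derived category, of a finite complex with terms $\mathrm{St}^*\ot V_i$. These terms are projective over $u$. Hence $H^*(u,E^*)=\Ext^*_u(E,\C)$ is finite dimensional. By fact (2) of Subsection \ref{dg}, this is the cohomology of $\Lambda\boxtimes J'$ up to a shift. So $\C\ot^L_\sS J'$ has finite dimensional cohomology. As $J'$ is bounded below, its minimal semifree resolution over $\sS$ has finite rank. Thus $\cO(\cN)=H^*(J')$ is finitely generated over $\sS$, which forces $c\neq0$.

It follows that $H^*(J')\simeq\sS/(p_2,\dots,p_n)$ as an $\sS$-module. This module has the Koszul resolution $\sS\ot\bigwedge(\eta_2,\dots,\eta_n)$, where $d\eta_i=p_i$ and $\eta_i$ is invariant of degree $2i-1$. We map this resolution to $J'$. Send $1$ to an invariant cocycle generating $H^0(J')$, and extend over the monomials in the $\eta_i$ by induction on their length. Each obstruction is a $G$-invariant class of positive degree in $\cO(\cN)$. It vanishes because $\cO(\cN)^G=\C$. The resulting map is a quasi-isomorphism.
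\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Completion is flat, and $u$ acts trivially on $\widehat K$. By Propositions \ref{derived} and \ref{kunneth} and Lemma \ref{nilcone},
$$\widehat{S_n(M,v)}\simeq H^0(U,\widehat K\boxtimes J)=H^0\big((\widehat K\boxtimes J')^G\big)\simeq H^0\big((\widehat K\boxtimes\cO(\cN))^G\big)=\widehat{\cH_n(M)}.$$
Two finitely generated modules over a Noetherian local ring are isomorphic if their completions are \cite[Proposition 2.5.8]{EGA}. This proves the theorem, and Corollary \ref{indep} follows.
\end{proof}

\section{Multiplicity free characters and rigid characters}

In this section we prove Theorem \ref{free}. We keep the notation of Section \ref{secmain} and write $\fh$ for the Lie algebra of $H$. By Theorem \ref{main}, it suffices to show that $\widehat{\cH_n(M)}\simeq H^0(\widehat K)^G$.

Let $w=\sum_a(s_a\circ\mu)\,\xi_a\in Z\ot\sS$. We will use the fact that the image of the differential of $\mu$ at $\rho$ is $\fh^\perp$ \cite{Go}. Equivalently,
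\begin{equation}\label{goldman}
\text{the function }w(-,\xi)\text{ on }G^{2g}\text{ is critical at }\rho\iff\xi\in\fh .
\end{equation}

\subsection{Multiplicity free characters}

In this case $H$ is diagonalizable, so $\fh\cap\cN=\{0\}$.

The complex $\tau_{\geq-k}P^{cl}$ consists of finitely generated projective $Z$-modules, because $Z$ is regular of dimension at most $k$. On its tensor product with $\sS$, the operator $\delta=d+\sum\theta_a\xi_a$ satisfies $\delta^2=w$. Choose a connection $\nabla$ on each term. For a vector field $\partial$ on $G^{2g}$, the operator $\delta'=[\nabla_\partial,\delta]$ is $Z\ot\sS$-linear, and $\delta\delta'+\delta'\delta=\partial w$. Hence all the functions $\partial w$ annihilate $H^*(\widehat K\boxtimes\cO(\cN))$.

Consider their common zero locus in $\Spec\widehat Z\times\mathbb P(\cN)$. Its image in $\Spec\widehat Z$ is closed and $G$-stable, and it misses $\rho$ by \eqref{goldman}. So it is empty. Therefore every $\xi_a$ acts nilpotently on $H^*(\widehat K\boxtimes\cO(\cN))$. The \v Cech complex of the $\xi_a$ now shows that the natural equivariant map
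$$\widehat K\boxtimes R\Gamma_{\{0\}}\cO(\cN)\longrightarrow\widehat K\boxtimes\cO(\cN)$$
is a quasi-isomorphism.

The cone $\cN$ is a graded complete intersection of dimension $n^2-n$. Its local cohomology at $0$ lies only in degree $n^2-n$. The highest polynomial degree occurring in it is
$$(2+\dots+n)-(n^2-1)=-\tfrac12(n^2-n),$$
and that graded piece is $\C$. Since the $\xi_a$ have degree $2$, the dg module $R\Gamma_{\{0\}}\cO(\cN)$ has cohomology in total degrees $\leq0$, with $\C$ in degree $0$. The complex $\widehat K$ also lies in degrees $\leq0$. So $H^0(\widehat K\boxtimes\cO(\cN))\simeq H^0(\widehat K)$, and we conclude by taking $G$-invariants.

\subsection{Rigid characters}

In this case the tangent space of $Y_1\cap Y_2$ at $\rho$ is the tangent space of the orbit. So $H^0(\widehat K)=\cO(G/H)$, and we have to show that $\widehat{\cH_n(M)}=\C$.

Luna's slice theorem \cite{Lu} gives an equivariant algebra section of $\widehat Z\to\cO(G/H)$. Through it, $\widehat K$ is induced from an $H$-equivariant commutative dg $\Lambda$-algebra $K_\rho$, and
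$$(\widehat K\boxtimes\cO(\cN))^G=(K_\rho\boxtimes\cO(\cN))^H .$$

The intersection of $Y_1$ and $Y_2$ along the orbit is clean. Hence $H^*(K_\rho)$ is the exterior algebra on the annihilator of $T_\rho Y_1+T_\rho Y_2$. Since $Y_1$ and $Y_2$ are half dimensional, this annihilator has dimension $\dim G/H$. The class of $\theta_a$ is, up to sign, the covector $d(s_a\circ\mu)$. By \eqref{goldman}, the structure map therefore identifies $H^*(K_\rho)$ with the quotient $\bigwedge(\fg/\fh)$ of $\Lambda$.

Adjoin to $\Lambda$ polynomial variables of degree $-2$ whose differentials form a basis of $\fh$. The resulting dg algebra maps $H$-equivariantly to both $K_\rho$ and $\bigwedge(\fg/\fh)$, and both maps are quasi-isomorphisms. So we may replace $K_\rho$ by $\bigwedge(\fg/\fh)$.

Put $e=\dim\fg/\fh$. The image $\bar H$ of $H$ in $\bar G=PGL(n,\C)$ is connected, and it acts trivially on $\bigwedge^e(\fg/\fh)$. The complex $\bigwedge(\fg/\fh)\boxtimes\sS$ is the Koszul complex of $\fh\subset\fg$, so it is quasi-isomorphic to $\cO(\fh)[e]$. Using the Koszul resolution of $\cO(\cN)$, we get
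$$(K_\rho\boxtimes\cO(\cN))^H\simeq\Big(\cO(\fh)^H\ot\bigwedge(\eta_2,\dots,\eta_n),\ d\eta_i=p_i|_\fh\Big)[e].$$
The complex in parentheses is Cartan's model for the cohomology of $\bar G/\bar H$ \cite{Ca}. This space is homotopy equivalent to a closed connected orientable manifold of dimension $e$. So $\widehat{\cH_n(M)}=H^e(\bar G/\bar H;\C)=\C$. This completes the proof of Theorem \ref{free}.

\section{Three manifolds with finite character scheme}\label{secfinite}

In this section we assume that $X_n(M)$ is finite and prove Theorem \ref{finite}. By Theorem \ref{main}, the number $d=\dim\cH_n(M)$ is the dimension of $S_n(M,\zeta)$ for every good $\zeta$. As in the theory of cyclotomic completions \cite{Ha}, we will use that roots of unity of order $p^a$ are $p$-adically close to $1$.

Let $\mathcal S$ be the skein module of $M$ over $\BZ[v^{\pm1}]$, and let $\mathcal S_\zeta$ be its specialization to $\BZ[\zeta]$.

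\subsection{Integral structures}

\begin{lemma}\label{integral}
There is an integer $\nu>0$ with the following properties.

(a) $\mathcal S_1[1/\nu]$ is a finitely generated $\BZ[1/\nu]$-module.

(b) For every good $\zeta$, the image of $\mathcal S_\zeta[1/\nu]$ in $S_n(M,\zeta)$ is a finitely generated $\BZ[\zeta,1/\nu]$-module.
\end{lemma}
\begin{proof}
We will use twice the following observation. If $B$ is a finitely generated commutative ring and $\dim B\ot\mathbb Q<\infty$, then $B[1/\nu]$ is a finitely generated $\BZ[1/\nu]$-module for some $\nu$.

(a) The skein relations at $v=1$ make $\mathcal S_1$ a commutative ring generated by knots, and the class of a knot depends, up to sign, only on its homotopy class. For some $\ell$ there is a multilinear identity with rational coefficients expressing $\mathrm{tr}(x_1\cdots x_\ell)$ through traces of shorter products of $n\times n$ matrices \cite{Pr}. It holds in the rational skein module at $v=1$ of a genus $\ell$ handlebody \cite{Si}, so it holds there after inverting one integer. Embed this handlebody in $M$ along arbitrary elements of $\pi_1(M)$. Induction on word length shows that, after inverting that integer, $\mathcal S_1$ is generated by finitely many knots. Since $\mathcal S_1\ot\C=\cO(X_n(M))$, the observation applies.

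(b) Let $B=\BZ[G^g]^G$, the ring of invariants of the group scheme $SL(n)$ over $\BZ$. It is a finitely generated ring by Seshadri's theorem \cite{Se}. By the observation, we may enlarge $\nu$, independently of $\zeta$, so that the image of $B[1/\nu]$ in $\cO(X_n(M))$ is a finitely generated $\BZ[1/\nu]$-module.

Let $L\subset L_1$ be the stated skein module of $H_1$ over $\BZ[\zeta]$. It is the $g$-th tensor power of the integral form of $O_q(SLn)$ \cite{LS}. The ring $\BZ[\zeta][G^g]$ acts on it by multiplication with $m$-th powers of the generators $u_{ij}$. Since ordered monomials span, $L$ is a finitely generated module, and so is its submodule $L'=L\cap L_1^u$.

The coaction on $L'$ is integral and has coefficients in $\cO(G)$. By the monomial basis \cite{Ga}, the intersection of $\cO(G)$ with the integral form of $O_q(SLn)$ is $\BZ[\zeta][G]$. So $L'$ is an equivariant module for $SL(n)$ over $\BZ[\zeta]$. By \cite{Se} and flat base change, $L'^G$ is finitely generated over $B\ot\BZ[\zeta]$. Every web in $M$ is the image of an element of $L'^G$ under the $\cO(Y_1)^G$-linear map $L_1^U\to S_n(M,\zeta)$. This proves (b).
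\end{proof}

\subsection{Proof for Theorem \ref{finite}}

Choose a prime $p>n$ not dividing $\nu$, and put $h=v-1$. Let $\mathbf S$ be the $(p,h)$-adic completion of $\mathcal S$. By Lemma \ref{integral}(a), it is a finitely generated $\BZ_p[[h]]$-module, and
$$\mathbf S/h^k\mathbf S=(\mathcal S/h^k\mathcal S)\ot\BZ_p$$
for all $k$. So its rank is
$$\operatorname{rank}\mathbf S=\lim_{k\to\infty}\frac1k\dim_\C S_n(M)/h^kS_n(M)=\operatorname{rank}\widehat S_n(M).$$

Let $\zeta$ have order $p^a$ with $a\geq1$. It is a good root of unity. The specialization $\mathbf S_\zeta$ of $\mathbf S$ at $v=\zeta$ is the $p$-adic completion of $\mathcal S_\zeta$. A nonzero element of $\BZ_p[[h]]$ has only finitely many zeros in the open unit disk. So we can choose $a$ such that the rank of $\mathbf S_\zeta$ over $\BZ_p[\zeta]$ equals $\operatorname{rank}\mathbf S$.

Now localize $\mathcal S_\zeta$ at $p$, obtaining a module over the discrete valuation ring $\BZ_{(p)}[\zeta]$. By Lemma \ref{integral}(b), its torsion free quotient is free of rank $d$. So it is the direct sum of this free module and a torsion module $\mathcal T$. The quotient $\mathcal T/(\zeta-1)\mathcal T$ is finite by Lemma \ref{integral}(a). Hence $\mathcal T$ is the sum of a divisible module and a finite module, and its completion is finite. Thus $\mathbf S_\zeta$ has rank $d$, and $d=\operatorname{rank}\widehat S_n(M)$.

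Finally, the image of $S_n(M)$ generates the finitely generated $\C[[h]]$-module $\widehat S_n(M)$. So $S_n(M)\ot\C((h))\to\widehat S_n(M)[h^{-1}]$ is surjective, which gives the inequality. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The assumption implies that $\cO(X_n(M))=S_n(M,1)$ is finite dimensional. For all but finitely many $\zeta$, the dimension of $S_n(M,\zeta)$ is the rank of $S_n(M)$. By Corollary \ref{indep} this holds for every good $\zeta$. So there is no $(v-\zeta)$-torsion.

(b) Theorem \ref{free} gives $d=\dim\cO(X_n(M))$. By Theorem \ref{finite}, the rank of $\widehat S_n(M)$ equals the dimension of its fiber at $v=1$, so it is free. If $\pi_1(M)$ is finite, all representations are semisimple and rigid, so $X_n(M)$ is reduced with one point for each conjugacy class.
\end{proof}

\subsection{Further steps}

Suppose $x$ is not rigid and has a repeated summand. Theorem \ref{main} still determines $S_n(M,v)_x$, but the higher terms $\cO(\cN)_j$ may contribute, and we do not claim that the module is free. In particular, when $X_n(M)$ is finite and contains such a point, we have not decided whether $d$ equals $\dim\cO(X_n(M))$. By Theorem \ref{finite} we always have $d\leq\dim\cO(X_n(M))$, with equality exactly when $\widehat S_n(M)$ is free. We have also not treated roots of unity that are not good.

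\end{document}
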